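# Slepian functions on convex bodies and billiards in arbitrary dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenfunctions of the concentration operator for two arbitrary convex bodies in $\mathbb R^d$, where in general no commuting differential operator is available. We prove that, as the bandwidth $c$ tends to infinity, the plunge region is governed by the Minkowski billiard of the two bodies, each bounce taking a time proportional to $\log c$. If the billiard is ergodic, almost all Slepian functions in the plunge region equidistribute. If its periodic points form a null set, the Landau–Widom eigenvalue density persists, in the mean, in windows whose length is any fixed multiple of $1/\log c$. The symbol of a commuting differential operator must be a first integral of the billiard. No smoothness of the bodies is assumed.

## 1. Introduction

The prolate spheroidal wave functions (PSWFs) entered Fourier analysis as the solutions of the time-frequency concentration problem on an interval [22]. They satisfy both an integral equation and a Sturm–Liouville equation, and most of what is known about them comes from the latter. Slepian [21] posed the problem in several variables. For bounded sets $\Omega,\Sigma\subset\mathbb R^d$ and $c>0$, it leads to the eigenproblem
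$$
T\psi_j(x):=\Big(\frac c{2\pi}\Big)^d\int_\Omega\int_\Sigma e^{ic(x-y)\cdot\xi}\psi_j(y)\,d\xi\,dy=\lambda_j\psi_j(x),\qquad x\in\Omega. \tag{1.1}
$$
Here $0<\lambda_j<1$, and the orthonormal eigenfunctions $\psi_j$ are called Slepian functions. Slepian found a differential equation for them on the disk. Zhang, Li, Wang and Zhang [28] developed the theory on a ball of any dimension, starting from a Sturm–Liouville operator in Cartesian variables. On other regions the Slepian functions are mainly studied numerically (see, e.g., [20]).

The eigenvalues are better understood. Fix an interval $I$ with closure in $(0,1)$, and let $N$ be the number of $\lambda_j\in I$. These eigenvalues lie in the *plunge region*. The formula
$$
N\sim\kappa\,c^{d-1}\log c\int_I\frac{d\lambda}{\lambda(1-\lambda)},\qquad \kappa=\frac{\mu(\partial\Omega\times\partial\Sigma)}{(2\pi)^{d+1}}, \tag{1.2}
$$
is due to Landau and Widom [16] in one dimension. Its higher-dimensional form was conjectured by Widom and proved by Sobolev [23] for smooth and piecewise smooth domains. Here
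$$
d\mu=|n(x)\cdot\nu(\xi)|\,dS(x)\,dS(\xi),
$$
where $n,\nu$ are the outer unit normals. Upper bounds that are uniform in $I$ have recently been obtained in [1, 10, 15, 18]. These results do not describe the individual eigenfunctions, nor do they give the density of eigenvalues in shrinking intervals.

In this paper we address both questions for arbitrary convex $\Omega$ and $\Sigma$. The measure $\mu$ is the invariant measure of the Minkowski billiard of the pair [7], which is the ordinary billiard in $\Omega$ when $\Sigma$ is a ball. We show that this billiard is the classical dynamics underlying (1.1).

Our main result is an Egorov theorem (Theorem 4.1). Put
$$
E_j=\frac1{2\pi}\log\frac{\lambda_j}{1-\lambda_j},\qquad A_{jk}=\langle a(x,D/c)\psi_k,\psi_j\rangle,\qquad D=-i\nabla .
$$
The theorem implies that, for every real $t$,
$$
\frac1N\sum_{\lambda_j,\lambda_k\in I}|A_{jk}|^2e^{-it(E_j-E_k)\log c}\longrightarrow\int (a\circ\Phi_t)\,\overline a\,dm, \tag{1.3}
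$$
where $(\Phi_t,m)$ is the suspension of the billiard map with constant return time $2$. Quantum ergodicity follows (Theorem 4.2). For instance, if $\Omega$ is a stadium and $\Sigma$ is a disk, then for almost all $\lambda_j\in I$ the density $|\psi_j|^2$ is weakly close to normalized arc length on $\partial\Omega$.

Our second purpose is to refine (1.2). If the periodic points of the billiard form a null set, then for every $\ell>0$,
$$
\frac{\#\{j:\lambda\le\lambda_j<\lambda+\ell/\log c\}}{\ell\,c^{d-1}}\longrightarrow\frac{\kappa}{\lambda(1-\lambda)}\quad\text{in }L^1(I,d\lambda) \tag{1.4}
$$
(Theorem 5.1). This fails for two cubes, where all orbits are periodic.

To our knowledge these are the first results of this kind for (1.1). Their models are theorems about the Laplacian: quantum ergodicity [3, 19, 26], its version for billiards [6, 27], its converse [24], and the link between periodic orbits and eigenvalue clustering [4, 8, 11]. The mechanism here is different. The symbol of $T$ is an indicator function and has no Hamiltonian vector field. The motion takes place instead in the logarithm of the distance to the boundary. The heuristic that each chord of $\Omega$ carries a one-dimensional problem is due to Swingle [25], and wave packets adapted to the boundary were used for eigenvalue bounds in [10]. Our conclusions concern almost all eigenfunctions and almost all windows. We make no claim about every one of them, or about nonconvex sets.

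Section 2 describes the billiard and a half-space model. Section 3 constructs a symbol calculus in the plunge region. Section 4 proves the Egorov theorem and quantum ergodicity. Section 5 treats short windows and returns to the ball PSWFs.

## 2. Preliminaries: billiards and half-spaces

This section fixes the notation and introduces the two limiting objects.

### 2.1. Notation and a kernel estimate

Let $d\ge2$, and let $\Omega,\Sigma\subset\mathbb R^d$ be nonempty, bounded, open and convex. After translations, both contain $0$. Set
$$
h=1/c,\quad L=\log c,\quad P=1_\Omega,\quad Q=1_\Sigma(hD),\quad T=PQP,\quad \Pi=1_I(T),\quad N=\operatorname{tr}\Pi .
$$
These operators act on $L^2(\mathbb R^d)$. The $\psi_j$ are any orthonormal eigenbasis for (1.1), extended by zero. Limits are taken along an arbitrary sequence $c\to\infty$, and constants $C$ do not depend on $c$.

Let $\rho=1-|\cdot|_\Omega$, where $|\cdot|_\Omega$ is the Minkowski functional. Then $\rho$ is Lipschitz, $|\rho|$ is comparable to the distance to $\partial\Omega$, and $|\{|\rho|<r\}|\le Cr$ for $r\le2$.

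Let $k_h$ be the convolution kernel of $Q$. For a fixed $C_1$, put
$$
k_h^*(u)=\sup_{|e|\le C_1}\big(|k_h|+h|\nabla k_h|\big)(u+he).
$$

**Lemma 2.1.** *For $r\ge0$,*
$$
\int_{|u|\ge r}k_h^*(u)^2\,du\le \frac{Ch^{1-d}}{h+r}. \tag{2.1}
$$

*Proof.* By scaling we may take $h=1$. Plancherel's theorem gives
$$
\int|k_1(u)|^2|e^{iu\cdot\eta}-1|^2du=C|\Sigma\triangle(\Sigma+\eta)|\le C|\eta|.
$$
Averaging over $|\eta|\le1/r$, and using $k_1\in L^2$, proves (2.1) for $k_1$. Next, $k_1=k_1*\chi$ for some Schwartz function $\chi$. By Cauchy–Schwarz, $(k_1^*)^2\le|k_1|^2*\chi^*$ with $\chi^*$ rapidly decreasing. Convolution with $\chi^*$ preserves the bound. ∎

### 2.2. The billiard

Let $Z=\partial\Omega\times\partial\Sigma$, $\varsigma=\operatorname{sgn}(n\cdot\nu)$ and $Z_\pm=\{\varsigma=\pm1\}$. If $\varsigma(x,\xi)\ne0$, the line $\xi+\mathbb Rn(x)$ meets $\partial\Sigma$ in exactly one other point $\xi^*$. Likewise, $x+\mathbb R\nu(\xi)$ meets $\partial\Omega$ in exactly one other point $x^*$. Define
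$$
\iota_\Sigma(x,\xi)=(x,\xi^*),\qquad\iota_\Omega(x,\xi)=(x^*,\xi).
$$

For fixed $x$, orthogonal projection onto $n(x)^\perp$ carries $|n\cdot\nu|\,dS(\xi)$, on each of the sets $\{\varsigma=\pm1\}$, to Lebesgue measure on the projection of $\Sigma$. Hence $\iota_\Sigma$ is an almost everywhere defined involution that preserves $\mu$ and exchanges $Z_+$ and $Z_-$. The same holds for $\iota_\Omega$. The *billiard map* is
$$
\beta=\iota_\Omega\iota_\Sigma:Z_+\to Z_+ .
$$
If $\Sigma$ is the unit ball, $\iota_\Sigma$ is specular reflection and $\iota_\Omega$ is free flight.

Let $M=Z\times(0,1)$, and let $m$ be the probability measure proportional to $d\mu\,d\tau$. The flow $\Phi_t$ on $M$ moves $\tau$ with velocity $\varsigma(z)$. When $\tau$ reaches $1$, the point $z$ is replaced by $\iota_\Sigma z$. When $\tau$ reaches $0$, it is replaced by $\iota_\Omega z$. This is the suspension of $\beta$ with return time $2$, so it is ergodic exactly when $\beta$ is. The coordinate $\tau$ will correspond to distance $h^\tau$ from $\partial\Omega$.

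The unitary group $\sigma\mapsto\sigma\circ\Phi_t$ on $L^2(m)$ has generator $\mathcal X=\varsigma\partial_\tau$, with domain
$$
\big\{\sigma\in H^1((0,1);L^2(\mu)):\ \sigma(\cdot,1)\text{ is }\iota_\Sigma\text{-invariant},\ \sigma(\cdot,0)\text{ is }\iota_\Omega\text{-invariant}\big\}. \tag{2.2}
$$
The spectral measure $\mathfrak m_\sigma$ is defined by $\langle\sigma\circ\Phi_t,\sigma\rangle=\int e^{-it\omega}d\mathfrak m_\sigma(\omega)$.

### 2.3. The half-space model

For unit vectors $n,\nu$, put
$$
P_0=1_{\{n\cdot y<0\}},\quad Q_0=1_{\{\nu\cdot D<0\}},\quad T_0=P_0Q_0P_0,\quad\Pi_0=1_I(T_0).
$$
If $n\cdot\nu=0$, then $Q_0$ commutes with all functions of $n\cdot y$. In that case $T_0$ is a projection and $\Pi_0=0$.

Otherwise, write $y=-r\nu/(n\cdot\nu)+y^\perp$ with $y^\perp\in n^\perp$. Then $r=-n\cdot y$ and $\nu\cdot D=-(n\cdot\nu)D_r$. All four operators act only in $r$, and we denote their one-dimensional factors by $P_1,Q_1,T_1,\Pi_1$. Here $P_1=1_{\{r>0\}}$, and $Q_1-\frac12$ has kernel $\frac{i\varsigma}{2\pi}\,\mathrm{p.v.}\frac1{r-r'}$.

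The kernel of $T_1-T_1^2=P_1Q_1(1-P_1)Q_1P_1$ is
$$
\frac1{4\pi^2}\int_0^\infty\frac{du}{(r+u)(r'+u)}=\frac1{4\pi^2}\,\frac{\log r-\log r'}{r-r'}.
$$
This gives the identity on which the paper rests:
$$
P_1[Q_1,\log |r|]P_1=-2\pi i\varsigma\,(T_1-T_1^2). \tag{2.3}
$$

The diagonalization of $T_1$ is classical (cf. [14]). We have $\mathrm{p.v.}\int_0^\infty u^{a-1}(1-u)^{-1}du=\pi\cot\pi a$ for $0<\operatorname{Re}a<1$. So the Mellin transform turns $T_1$ on $L^2(0,\infty)$ into multiplication by $(1+e^{-2\pi\varsigma E})^{-1}$, $E\in\mathbb R$. In particular, its spectrum there is absolutely continuous.

Fix a real $\theta\in C_c^\infty(1,2)$ with $\int\theta^2\,dr/r=1$. Then
$$
\|\chi(T_1)\theta\|_{\rm HS}^2=\frac1{4\pi^2}\int_0^1\frac{|\chi(\lambda)|^2}{\lambda(1-\lambda)}\,d\lambda, \tag{2.4}
$$
and the same holds for every dilate of $\theta$.

## 3. A symbol calculus in the plunge region

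We now attach an operator on $\operatorname{ran}\Pi$ to each function on $M$. The method is to magnify phase space near the points of $Z$.

### 3.1. Tangent operators and observables

For $x,\xi\in\mathbb R^d$ and $\delta>0$, define the unitary operator
$$
W_{x,\xi,\delta}f(y)=\delta^{-d/2}e^{i\xi\cdot(y-x)/h}f\big((y-x)/\delta\big).
$$
For $p=(x,\xi,\tau)\in M$, we always write
$$
\delta=h^\tau,\qquad\Lambda=\delta/h,\qquad B^p=W_{x,\xi,\delta}^*BW_{x,\xi,\delta}.
$$
Note that $\delta\to0$ and $\Lambda\to\infty$. If a uniformly bounded family $B=B_h$ satisfies $B^p\to B_0$ strongly, we call $B_0$ its *tangent* at $p$. Tangents respect sums and products. In this context, "almost every" refers to $dS\,dS\,d\tau$.

By Alexandrov's theorem on twice differentiability of convex functions [5] and homogeneity, almost every $x\in\partial\Omega$ satisfies
$$
\rho(x+y)=-\frac{n\cdot y}{n\cdot x}+O(|y|^2). \tag{3.1}
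$$
The same is true for $\Sigma$. We call $p$ *regular* if both expansions hold. At a regular $p$, the tangents of $P,Q,T$ are $P_0,Q_0,T_0$. Since $T_0$ has no eigenvalue in $(0,1)$, the tangent of $\chi(T)$ is $\chi(T_0)$ whenever $\chi$ is continuous except for finitely many jumps in $(0,1)$.

**Definition 3.1.** A uniformly bounded family $A$ is an *observable* with *symbol* $\sigma_A$ if, at almost every $p$, the tangents of $A$ and $A^*$ are the scalars $\sigma_A(p)$ and $\overline{\sigma_A(p)}$.

Let $a\in C_b^\infty(\mathbb R^{2d})$, meaning that $a$ and all its derivatives are bounded. Then $a(x,hD)$ is an observable with symbol $a|_Z$. Indeed, the rescaled symbols $a(x+\delta y,\xi+\eta/\Lambda)$ are bounded in $C_b^\infty$ and converge locally uniformly to $a(x,\xi)$. So the operators and their adjoints are uniformly bounded and converge on Schwartz functions.

To detect $\tau$, put
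$$
\tilde\rho=\min\{1,\max\{|\rho|,h\}\},\qquad\tau_h=L^{-1}\log(1/\tilde\rho)\in[0,1].
$$
By (3.1), multiplication by $g(\tau_h)$ is an observable with symbol $g(\tau)$ for each $g\in C[0,1]$. It follows that symbols of observables are dense in $L^q(m)$ for $1\le q<\infty$.

### 3.2. Decomposition into scales

Let $\theta_\delta=\theta(\rho/\delta)$, and let $e_\delta$ be the indicator of the layer $\{y\in\Omega:\delta\le\tilde\rho\le2\delta\}$. This layer contains the support of $\theta_\delta$ and has measure at most $C\delta$. We have $0\le P-L\int_0^1\theta_\delta^2\,d\tau\le e_h$. Therefore, if $R=RP$,
$$
0\le\|R\|_{\rm HS}^2-L\int_0^1\|R\theta_\delta\|_{\rm HS}^2\,d\tau\le\|Re_h\|_{\rm HS}^2. \tag{3.2}
$$

Let $\log_K$ denote the logarithm truncated to the range $[-K,K]$. For $g\in C^1[0,1]$ and $\tau\in[0,1]$, set
$$
w=Lg(\tau_h),\qquad w_K=Lg\big(\tau-L^{-1}\log_K(\tilde\rho/\delta)\big)-Lg(\tau). \tag{3.3}
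$$
Then $|w_K|\le CK$ and $|\nabla w_K|\le Ce^K/\delta$.

**Lemma 3.1.** *Uniformly in $\tau\in[0,1]$ and $K\ge2$,*
$$
\|[Q,P]e_\delta\|_{\rm HS}^2+\|[Q,w]e_\delta\|_{\rm HS}^2\le Ch^{1-d},\qquad
\|[Q,w-w_K]e_\delta\|_{\rm HS}^2\le CK^2e^{-K}h^{1-d}.
$$

*Proof.* The kernel of $[Q,b]$ is $k_h(y-y')(b(y')-b(y))$. For $\delta>h$, the layer is at distance at least $\delta/C$ from the complement of $\Omega$, so (2.1) bounds the first term. For $\delta=h$, use (2.1) with $r=0$.

The function $w-w_K-Lg(\tau)$ vanishes where $|\log(\tilde\rho/\delta)|\le K$, in particular on the layer. Elsewhere it is bounded by $C|\log(\tilde\rho/\delta)|$. For $j\ge2$, consider two sets.

- The set $\{e^j\le\tilde\rho/\delta<e^{j+1}\}$ is at distance at least $e^j\delta/C$ from the layer.
- The set $\{e^{-j-1}<\tilde\rho/\delta\le e^{-j}\}$ has measure at most $Ce^{-j}\delta$ and is at distance at least $\delta/C$ from the layer.

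By (2.1), each contributes at most $Cj^2e^{-j}h^{1-d}$. Summing over $j\ge\lfloor K\rfloor$ proves the last estimate. Finally,
$$
\|[Q,w_2]e_\delta\|_{\rm HS}^2\le C\delta\int|k_h(u)|^2\min\{1,|u|^2/\delta^2\}\,du\le Ch^{1-d}.
$$
Together with the case $K=2$ of the last estimate, this bounds $[Q,w]e_\delta$. ∎

We analyse each scale with wave packets. Fix $\phi\in C_c^\infty(\mathbb R^d)$ of norm $1$. Plancherel's theorem gives
$$
\|R\theta_\delta\|_{\rm HS}^2=(2\pi h)^{-d}\iint\|R\theta_\delta W_{x',\xi',\delta}\phi\|^2\,dx'\,d\xi'. \tag{3.4}
$$
Substitute $x'=(1+\delta s_1)x$ and $\xi'=(1+s_2/\Lambda)\xi$, with $(x,\xi)\in Z$. This yields
$$
h^{d-1}\|R\theta_\delta\|_{\rm HS}^2=(2\pi)^{-d}\int_Z\int_{\mathbb R^2}J_h\,\|R^pv_h\|^2\,ds\,dS\,dS, \tag{3.5}
$$
where
$$
J_h=J\,(1+\delta s_1)_+^{d-1}(1+s_2/\Lambda)_+^{d-1},\qquad J=(x\cdot n)(\xi\cdot\nu),
$$
$$
v_h(y)=\theta\big(\rho(x+\delta y)/\delta\big)\,e^{is_2\xi\cdot y}\phi(y-s_1x).
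$$
At a regular $p$, (3.1) gives $\|v_h-v\|=O(\delta)$, where
$$
v(y)=\theta_x(r)\,e^{is_2\xi\cdot y}\phi(y-s_1x),\qquad\theta_x(r)=\theta\big(r/(x\cdot n)\big),\qquad r=-n\cdot y.
$$

Suppose $n\cdot\nu\ne0$. The parameters translate $\phi$ in the variable $r$ by $-s_1\,x\cdot n$ and modulate it in $r$ by $-s_2\,\xi\cdot\nu/(n\cdot\nu)$. In $y^\perp$ they act unitarily. The one-dimensional, vector-valued form of (3.4) therefore gives, for any bounded operator $R_1$ in the variable $r$,
$$
\int_{\mathbb R^2}J\,\|(R_1\otimes1)v\|^2ds=2\pi|n\cdot\nu|\,\|R_1\theta_x\|_{\rm HS}^2. \tag{3.6}
$$

**Lemma 3.2.** *Fix $\tau\in(0,1)$. Let $R=\sum_iB_i[Q,b_i]$ be a finite sum, where the operators $B_i$ and the functions $b_i$ are uniformly bounded, and each $b_i$ is locally Lipschitz on $\{\delta<\rho<2\delta\}$ with $|\nabla b_i|\le C/\delta$. Suppose that, for almost every $z\in Z$, the tangent of $R$ at $(z,\tau)$ has the form $R_1\otimes1$ if $n\cdot\nu\ne0$, and is zero otherwise. Then*
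$$
(2\pi h)^{d-1}\|R\theta_\delta\|_{\rm HS}^2\longrightarrow\int_Z\|R_1\theta_x\|_{\rm HS}^2\,d\mu .
$$

*Proof.* By (3.6), we only have to justify passing to the limit in (3.5). The integrand vanishes unless $|s_1|\le C$.

After removing the factor $e^{is_2\xi\cdot y}$, the functions $v_h$ and $b_i^pv_h$ are bounded in $H^1$. The point $s_2\xi$ is at distance at least $|s_2|/C$ from the boundary of $\Lambda(\Sigma-\xi)$, which is the frequency set of $Q^p$. Take $Q'=Q^p$ for $s_2>0$ and $Q'=1-Q^p$ for $s_2<0$. Then
$$
\|[Q^p,b_i^p]v_h\|\le\|Q'b_i^pv_h\|+C\|Q'v_h\|\le\frac C{1+|s_2|}.
$$
Thus dominated convergence applies in the region $s_2\le\Lambda$, where $J_h$ is bounded.

The remaining region is $\xi'\notin2\Sigma$, and there we return to (3.4). Let $f$ be $\theta_\delta W_{x',0,\delta}\phi$ or its product with $b_i$. Since $\|hDf\|\le C/\Lambda$, Fubini's theorem on the Fourier side gives
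$$
\int_{\xi'\notin2\Sigma}\|Q(e^{i\xi'\cdot y/h}f)\|^2d\xi'\le C\Lambda^{-2}.
$$
The point $x'$ ranges over a set of measure $O(\delta)$. So this region contributes $O(h^{-d}\delta\Lambda^{-2})=o(h^{1-d})$. ∎

### 3.3. Quantization

Write $\|R\|_*^2=\|R\|_{\rm HS}^2/N$. The first assertion below is Widom's formula, which we need for general convex bodies.

**Theorem 3.1.** *Formula (1.2) holds, and $\operatorname{tr}(T-T^2)\sim\kappa h^{1-d}L$. Moreover, if $B$ has a tangent $B_0$ with $B_0\Pi_0=\sigma(p)\Pi_0$ at almost every $p$, then*
$$
\|B\Pi\|_*\longrightarrow\|\sigma\|_{L^2(m)}. \tag{3.7}
$$

*Proof.* Since $T-T^2=PQ(1-P)[Q,P]$, we can write $\Pi=B'[Q,P]$ with $B'$ uniformly bounded. Apply (3.2) to $R=B\Pi$. Lemma 3.1 bounds the error and dominates the integrand. Lemma 3.2 and (2.4) give the limit of the integrand. Hence
$$
\frac{h^{d-1}}L\|B\Pi\|_{\rm HS}^2\longrightarrow\kappa\,\|\sigma\|^2_{L^2(m)}\int_I\frac{d\lambda}{\lambda(1-\lambda)}.
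$$
The choice $B=1$ gives (1.2), and then (3.7) follows. The same argument with $R=(1-P)[Q,P]$ gives the trace of $R^*R=T-T^2$. ∎

Let $\mathfrak B$ be the Banach space of $\|\cdot\|_*$-bounded sequences of operators on $\operatorname{ran}\Pi$, modulo null sequences, with norm $\limsup\|\cdot\|_*$. By (3.7), the rule $\sigma_A\mapsto\Pi A\Pi$ is well defined and extends to a linear isometry
$$
\mathcal J:L^2(m)\to\mathfrak B .
$$
Every representative $Y$ of $\mathcal J\sigma$ satisfies $\|Y\|_*\to\|\sigma\|$, so inner products converge as well. Applying (3.7) to $B=\Pi[T,A]$ and using density, we also get
$$
[T,\mathcal J\sigma]=0\quad\text{in }\mathfrak B. \tag{3.8}
$$

## 4. Slepian functions as eigenfunctions of a quantized billiard

By (3.8), commutators with $T$ vanish to leading order. In this section we find the billiard in the next term, of order $1/L$. On $\operatorname{ran}\Pi$, define
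$$
H=E(T),\qquad E(\lambda)=\frac1{2\pi}\log\frac\lambda{1-\lambda},\qquad\mathsf DY=-iL[H,Y].
$$
The map $\mathsf D$ is skew-adjoint for the Hilbert–Schmidt inner product.

### 4.1. Observables that commute with the spatial cutoff

We use operators of the form
$$
A=b\,U\,g(\tau_h),\qquad Uf=f\circ\Gamma,\qquad\Gamma(y)=y+hX(y), \tag{4.1}
$$
where $b$ is Lipschitz and compactly supported, with $|b|\le1$. There are two types.

*Type I.* Here $g\in C_c^\infty(0,1)$, and $X=X_0$ is a constant vector.

*Type II.* Here $g(\tau)=\tau$. Choose orthonormal coordinates $y=(\bar y,y_d)$ and a neighbourhood of a boundary point in which $\Omega=\{y_d>\varphi(\bar y)\}$, with $\varphi$ convex and Lipschitz on $\mathbb R^{d-1}$. Let $b$ be supported in a fixed compact subset of this chart. For $e\in\mathbb R^{d-1}$, set
$$
X(y)=\Big(e,\frac{\varphi(\bar y+he)-\varphi(\bar y)}h\Big),\qquad X_0(x)=\big(e,\,e\cdot\nabla\varphi(\bar x)\big).
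$$
For a given $\varepsilon>0$, we also require that the support of $b$ project into
$$
G_\varepsilon=\{\bar y:\operatorname{diam}\partial\varphi(\bar y)<\varepsilon\}.
$$
This set is open, by upper semicontinuity of the subdifferential, and it has full measure.

In both cases $\Gamma$ is a measure-preserving bijection, so $U$ is unitary. Moreover, $A$ commutes with $P$ for small $h$. For type I, this is because the support of $g(\tau_h)$ is at distance much larger than $h$ from $\partial\Omega$. For type II, it is because $\Gamma$ preserves $y_d-\varphi(\bar y)$.

We have
$$
U^pf(y)=e^{i\xi\cdot X(x+\delta y)}f\big(y+X(x+\delta y)/\Lambda\big).
$$
Also $X(x+\delta y)\to X_0(x)$; for type II this holds whenever $\varphi$ is differentiable at $\bar x$. Thus $A$ is an observable, with
$$
\sigma_A=a\,g(\tau),\qquad a(x,\xi)=b(x)e^{i\xi\cdot X_0(x)}.
$$
For type II, $X_0(x)\perp n(x)$, so $a$ is $\iota_\Sigma$-invariant. In both cases $\sigma_A$ belongs to the domain (2.2), and $\mathcal X\sigma_A=\varsigma\,a\,g'(\tau)$.

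**Lemma 4.1.** *Let $w$ be as in (3.3), and put $\varepsilon=0$ for type I. Then*
$$
\|[Q,bU]\,wP\|_{\rm HS}^2\le C\varepsilon h^{1-d}L+O(h^{1-d}),
$$
*where $C$ is independent of $\varepsilon$ and $b$.*

*Proof.* Put $\tilde b=b\circ\Gamma^{-1}$ and $\tilde X=X\circ\Gamma^{-1}$. The kernel of $[Q,bU]$ at $(y+u,y)$ is
$$
\tilde b(y)\,k_h\big(u+h\tilde X(y)\big)-b(y+u)\,k_h\big(u+hX(y+u)\big).
$$
So the squared norm is at most $2\int k_h^*(u)^2(\Delta_1+\Delta_2)(u)\,du$, where
$$
\Delta_1(u)=\int_\Omega|w(y)|^2|\tilde b(y)-b(y+u)|^2dy,
$$
$$
\Delta_2(u)=\int_\Omega|w(y)|^2|b(y+u)|^2|\tilde X(y)-X(y+u)|^2dy .
$$
Since $g(0)=0$, we have $|w|\le C\log(1/\rho)$ on $\Omega$, and this bound is square integrable. Hence $\Delta_1(u)=O(\min\{1,(|u|+h)^2\})$. By (2.1), it contributes $O(h^{1-d})$.

For type I, $\Delta_2=0$. For type II, compactness and upper semicontinuity give $u_0>0$ such that, for small $h$,
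$$
|\tilde X(y)-X(y+u)|\le C\varepsilon\qquad\text{if }|u|\le u_0,\ \ y+u\in\operatorname{supp}b .
$$
The difference on the left does not depend on $y_d$. The last component of $X$ equals $\int_0^1e\cdot\nabla\varphi(\bar y+she)\,ds$, and $\nabla\varphi\in BV_{\rm loc}$ by convexity [5]. So the integral of this difference over a bounded set of $\bar y$ is at most $C(|u|+h)$. Also $\int|w|^2dy_d\le C$ near the support of $b$, because $\rho$ is comparable to $y_d-\varphi(\bar y)$ there.

It follows that $\Delta_2(u)\le C\varepsilon(|u|+h)$ for $|u|\le u_0$, while $\Delta_2\le C$ everywhere. Summing (2.1) over the $O(L)$ dyadic shells between $h$ and $u_0$ proves the lemma. ∎

**Lemma 4.2.** *For $A$ as in (4.1),*
$$
\|\mathsf D(\Pi A\Pi)-\mathcal J\mathcal X\sigma_A\|_{\mathfrak B}\le C\sqrt\varepsilon,
$$
*where $C$ is independent of $\varepsilon$ and $b$.*

*Proof.* Since $A$ commutes with $P$,
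$$
L[T,A]=PbU[Q,w]P+P[Q,bU]wP. \tag{4.2}
$$
Let $\chi(\lambda)=1_I(\lambda)/(2\pi i\lambda(1-\lambda))$. For an arbitrary observable $A'$, consider
$$
R=\chi(T)\,bU[Q,w]P-A'\Pi .
$$
We claim that
$$
\|R\|_*\longrightarrow\|\mathcal X\sigma_A-\sigma_{A'}\|_{L^2(m)}. \tag{4.3}
$$

Fix $\tau$ outside a null set, and replace $w$ by $w_K$. By Lemma 3.1, this changes $h^{(d-1)/2}\|R\theta_\delta\|_{\rm HS}$ by at most $CKe^{-K/2}$. By (3.1), the tangent of $w_K$ is $-g'(\tau)\log_K(|r|/(x\cdot n))$. Since $P\theta_\delta=\theta_\delta$, Lemma 3.2 applies, with
$$
R_1=-a\,g'(\tau)\,\chi(T_1)\big[Q_1,\log_K(|r|/(x\cdot n))\big]-\sigma_{A'}\Pi_1 .
$$
For $r,r'>0$, the kernel of this commutator is dominated in modulus by the kernel in (2.3), and tends to it as $K\to\infty$. Since $(T_1-T_1^2)\theta_x$ is Hilbert–Schmidt, (2.3) gives
$$
R_1\theta_x\longrightarrow\big(\varsigma\,a\,g'(\tau)-\sigma_{A'}\big)\Pi_1\theta_x
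$$
in Hilbert–Schmidt norm. The convergence is uniform in $z$ by dilation invariance. Letting first $c\to\infty$ and then $K\to\infty$, we obtain from (2.4)
$$
(2\pi h)^{d-1}\|R\theta_\delta\|_{\rm HS}^2\longrightarrow\frac1{4\pi^2}\int_I\frac{d\lambda}{\lambda(1-\lambda)}\int_Z|\mathcal X\sigma_A-\sigma_{A'}|^2(z,\tau)\,d\mu .
$$
Now (3.2), Lemma 3.1 and (1.2) give (4.3).

Put $Y=\chi(T)L[T,\Pi A\Pi]$. Compress (4.2) and (4.3) by $\Pi$, use Lemma 4.1, and let $\sigma_{A'}$ tend to $\mathcal X\sigma_A$. We find
$$
\|Y-\mathcal J\mathcal X\sigma_A\|_{\mathfrak B}\le C\sqrt\varepsilon .
$$
In the eigenbasis, the entries of $Y$ are $-iLE'(\lambda_j)(\lambda_j-\lambda_k)A_{jk}$, and those of $\mathsf D(\Pi A\Pi)$ are $-iL(E_j-E_k)A_{jk}$. They differ by at most $C|\lambda_j-\lambda_k||Y_{jk}|$. Hence, by (3.8),
$$
\|\mathsf D(\Pi A\Pi)-Y\|_{\mathfrak B}\le C\|[T,Y]\|_{\mathfrak B}\le C\sqrt\varepsilon. \qquad∎
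$$

### 4.2. The Egorov theorem

**Theorem 4.1.** *For any two convex bodies, every $\sigma\in L^2(m)$ and every $t\in\mathbb R$,*
$$
e^{-itH\log c}\,(\mathcal J\sigma)\,e^{itH\log c}=\mathcal J(\sigma\circ\Phi_t)\quad\text{in }\mathfrak B. \tag{4.4}
$$
*Consequently, for every observable $A$, with $A_{jk}=\langle A\psi_k,\psi_j\rangle$, and every bounded continuous function $G$,*
$$
\frac1N\sum_{\lambda_j,\lambda_k\in I}|A_{jk}|^2\,G\big((E_j-E_k)\log c\big)\longrightarrow\int G\,d\mathfrak m_{\sigma_A}. \tag{4.5}
$$

*Proof.* We compare resolvents, as in the Trotter–Kato theorem. The maps $(1\pm\mathsf D)^{-1}$ act as contractions on $\mathfrak B$. For $\sigma$ in the domain (2.2), let
$$
q(\sigma)=\max_\pm\big\|(1\pm\mathsf D)^{-1}\mathcal J(1\pm\mathcal X)\sigma-\mathcal J\sigma\big\|_{\mathfrak B}.
$$
This is a seminorm, continuous for the $H^1$ norm. Lemma 4.2 gives $q(\sigma_A)\le C\sqrt\varepsilon$ for the operators (4.1). We show that $q=0$. Write
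$$
\sigma=\sigma_0+\tau\,\sigma(\cdot,1)+(1-\tau)\,\sigma(\cdot,0),\qquad\sigma_0\in H_0^1((0,1);L^2(\mu)),
$$
and treat the three terms in turn.

*First term.* The type I symbols $b(x)e^{i\xi\cdot X_0}g(\tau)$ span a dense subspace of $H^1_0$. Hence $q(\sigma_0)=0$.

*Second term.* Let $b$ be as in type II, but without the condition involving $G_\varepsilon$. Multiply $b$ by cutoffs increasing to $1_{G_\varepsilon}(\bar y)$. By continuity, $q(\tau\,be^{i\xi\cdot X_0})\le C\sqrt\varepsilon$ for every $\varepsilon$, so this quantity is zero.

The functions $be^{i\xi\cdot X_0}$ span a dense subspace of the $\iota_\Sigma$-invariant functions in $L^2(\mu)$. Indeed, for fixed $x$, an invariant function is a function on the projection of $\Sigma$ onto $n(x)^\perp$. If it is orthogonal to all $be^{i\xi\cdot X_0}$, then for almost every $x$ its Fourier transform vanishes at $X_0(x)$ for all rational $e$. These vectors are dense in $n(x)^\perp$, so the function is zero. Hence $q(\tau\sigma(\cdot,1))=0$.

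*Third term.* We use duality. The unitary Fourier transform with kernel $(2\pi h)^{-d/2}e^{-iy\cdot\xi/h}$ turns $QPQ$ into the concentration operator of the pair $(\Sigma,-\Omega)$. It takes observables to observables, with symbols related by
$$
(x,\xi,\tau)\mapsto(\xi,-x,1-\tau).
$$
This map exchanges the two involutions. It reverses both $\varsigma$ and $\partial_\tau$, so it preserves $\mathcal X$.

The operator $V=QT^{-1/2}\Pi$ maps $\operatorname{ran}\Pi$ unitarily onto $\operatorname{ran}1_I(QPQ)$ and intertwines $T$ with $QPQ$. For every observable $A$, the tangent of $V^*AV-\Pi A\Pi$ is zero, so this operator vanishes in $\mathfrak B$ by (3.7). Thus conjugation by $V$ identifies $\mathcal J$, $\mathsf D$ and $q$ for the two pairs. The result for the second term, applied to $(\Sigma,-\Omega)$, gives $q((1-\tau)\sigma(\cdot,0))=0$.

We have proved that $(1\pm\mathsf D)^{-1}\mathcal J=\mathcal J(1\pm\mathcal X)^{-1}$. By the Stone–Weierstrass theorem,
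$$
F(i\mathsf D)\mathcal J=\mathcal JF(i\mathcal X),\qquad F\in C_0(\mathbb R).
$$
Applying this to $F(\omega)$ and to $e^{-it\omega}F(\omega)$ gives $e^{t\mathsf D}\mathcal J=\mathcal Je^{t\mathcal X}$ on the range of $F(i\mathcal X)$. The union of these ranges is dense, and (4.4) follows.

Taking the inner product of (4.4) with $\mathcal J\sigma$, for $\sigma=\sigma_A$, gives (4.5) for $G(\omega)=e^{-it\omega}$. Lévy's continuity theorem gives the general case. ∎

### 4.3. Quantum ergodicity

For $a\in C_b^\infty(\mathbb R^{2d})$, let $\langle a\rangle=\mu(Z)^{-1}\int_Za\,d\mu$. Let $a^\sharp$ be the orthogonal projection of $a$ onto the $\Phi_t$-invariant functions in $L^2(m)$.

**Theorem 4.2.** *Let $A=a(x,D/c)$. Then*
$$
\lim_{\eta\to0}\limsup_{c\to\infty}\frac1N\sum_{\substack{\lambda_j,\lambda_k\in I\\|E_j-E_k|\le\eta/\log c}}\big|A_{jk}-\langle a\rangle\delta_{jk}\big|^2=\|a^\sharp-\langle a\rangle\|_{L^2(m)}^2. \tag{4.6}
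$$
*This vanishes for every $a$ if and only if the billiard is ergodic. In that case, for every choice of eigenbasis,*
$$
\frac1N\sum_{\lambda_j\in I}\big|\langle a(x,D/c)\psi_j,\psi_j\rangle-\langle a\rangle\big|^2\longrightarrow0. \tag{4.7}
$$

*Proof.* Apply the weak convergence (4.5) to $A-\langle a\rangle$. The upper limit in (4.6) lies between the $\mathfrak m_{a-\langle a\rangle}$-measures of $(-\eta,\eta)$ and $[-\eta,\eta]$. Both tend to the mass at $0$, which is $\|a^\sharp-\langle a\rangle\|^2$.

If the billiard is ergodic, then $a^\sharp=\langle a\rangle$, and the diagonal terms give (4.7). If it is not, there is a nonzero invariant function of mean zero. This function does not depend on $\tau$, so some smooth $a$ is not orthogonal to it. For that $a$, (4.6) is positive. ∎

**Remark 4.1.** Let $\Sigma$ be a disk. The billiard is ergodic when $\Omega$ is a stadium [2], and for a dense $G_\delta$ set of convex polygons with a given number of sides [13]. Taking $a=b(x)$ in (4.7), we see that for all but $o(N)$ of the $\lambda_j\in I$,
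$$
\int_\Omega b\,|\psi_j|^2dx=\frac1{|\partial\Omega|}\int_{\partial\Omega}b\,dS+o(1).
$$

## 5. Eigenvalues in short windows and connections with the ball PSWFs

We now apply Theorem 4.1 to the eigenvalues, and then to the question of commuting operators.

### 5.1. The Landau–Widom density at scale $1/\log c$

Consider the measure
$$
\mathfrak n=\frac{h^{d-1}}{\kappa L}\sum_j\lambda_j(1-\lambda_j)\,\delta_{\lambda_j}.
$$
By Theorem 3.1, it converges weakly to Lebesgue measure on $[0,1]$. For $F\in L^1(\mathbb R)$, write $F_L(\lambda)=LF(L\lambda)$.

**Lemma 5.1.** *Let $F\ge0$ be the Fejér kernel with integral $1$ and spectrum $[-1/K,1/K]$. Then*
$$
\limsup_{c\to\infty}\|\mathfrak n*F_L-1_{[0,1]}\|_{L^1}\le C/K .
$$

*Proof.* Let $\|f\|_{\mathcal Y}=\|f\|_{H^{1/4}}+\|\hat f\|_{H^{1/4}}$. Multiplication by the indicator of a half-space is bounded on $H^{1/4}$ [17]. Hence $P_0$ and $Q_0$ are bounded on $\mathcal Y$, and
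$$
\|e^{iuT_0}\|_{\mathcal Y\to\mathcal Y}\le e^{C_0|u|},
$$
where $C_0$ depends only on $d$.

Fix a regular $p$. By (3.1), the multipliers $P^p$ and $P_0$ differ only where $|n\cdot y|\le C\delta|y|^2$. For $|y|\le\delta^{-1/3}$, this set lies in a slab of width $C\delta^{1/3}$, and we use the embedding $H^{1/4}(\mathbb R)\subset L^4(\mathbb R)$. For larger $|y|$, we use the weight $|y|^{1/4}$. This gives
$$
\|(P^p-P_0)f\|\le C\delta^{1/12}\|f\|_{\mathcal Y}.
$$
The same estimate holds for $Q$, with $1/\Lambda$ in place of $\delta$. Thus
$$
\|(T^p-T_0)f\|\le Ch^\gamma\|f\|_{\mathcal Y},\qquad\gamma=\min\{\tau,1-\tau\}/12 .
$$
For the packets in (3.5), with $s$ fixed, Duhamel's formula now gives
$$
\|e^{iuT^p}v_h-e^{iuT_0}v\|\le Ch^\gamma e^{C_0|u|}.
$$

Put $G_\lambda=(T-T^2)F_L(\lambda-T)\ge0$. The Fourier representation of $F_L$ involves only $|u|\le L/K$. Therefore, if $\gamma>C_0/K$,
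$$
\langle G_\lambda^pv_h,v_h\rangle=(F_L*f_v)(\lambda)+o(1).
$$
Here $f_v\in L^1$ is the density of $\lambda(1-\lambda)$ times the spectral measure of $T_0$ at $v$. The right side tends to $f_v(\lambda)$ for almost every $\lambda$. By (3.6) and (2.4),
$$
(2\pi)^{-d}\int_Z\int_{\mathbb R^2}J\,f_v(\lambda)\,ds\,dS\,dS=\kappa\quad\text{for almost every }\lambda\in(0,1).
$$

Apply the lower bound in (3.2) and formula (3.5) to $R=G_\lambda^{1/2}$. Keep only those $\tau$ for which $\gamma>C_0/K$. Fubini's theorem and Fatou's lemma give
$$
\liminf_{c\to\infty}(\mathfrak n*F_L)(\lambda)\ge1-24C_0/K\quad\text{for almost every }\lambda\in(0,1).
$$
Since $\mathfrak n*F_L$ is nonnegative and its integral tends to $1$, the lemma follows. ∎

**Theorem 5.1.** *For $\ell>0$, let*
$$
\Delta(\ell)=\limsup_{c\to\infty}\int_I\left|\frac{\#\{j:\lambda\le\lambda_j<\lambda+\ell/\log c\}}{\ell\,c^{d-1}}-\frac\kappa{\lambda(1-\lambda)}\right|d\lambda .
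$$

(i) *For any two convex bodies, $\Delta(\ell)\to0$ as $\ell\to\infty$.*

(ii) *If the periodic points of $\beta$ form a $\mu$-null set, then $\Delta(\ell)=0$ for every $\ell>0$.*

*Proof.* Let $\Psi=\ell^{-1}1_{(-\ell,0]}$. Then
$$
\Delta(\ell)\le C\limsup\|\mathfrak n*\Psi_L-1_{[0,1]}\|_{L^1}.
$$
For the kernel $F$ of Lemma 5.1, $\|\Psi-\Psi*F\|_{L^1}\to0$ as $\ell\to\infty$. Since $K$ is arbitrary, this proves (i).

For (ii), it suffices to show that, for every $f\in L^1(\mathbb R)$ and $\omega\in\mathbb R$,
$$
\big\|\mathfrak n*\big(f(\cdot-\omega)-f\big)_L\big\|_{L^1}\longrightarrow0. \tag{5.1}
$$
Indeed, integrating (5.1) in $\omega$ shows that both $\mathfrak n*\Psi_L$ and $\mathfrak n*F_L$ differ from $\mathfrak n*(\Psi*F)_L$ by $o(1)$ in $L^1$. We then let $K\to\infty$ in Lemma 5.1.

To prove (5.1), we construct an almost unitary observable that shifts the spectrum, in the spirit of Helton [8]. By density, we may assume $f\in C_c^1$. We may also restrict $\mathfrak n$ to a compact subinterval of $(0,1)$, since the remaining mass can be made arbitrarily small.

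Cut this subinterval into intervals of length at most $\eta$. Let $I$ now denote one of them, and pick $\lambda_I\in I$. By (1.2), $\mathfrak n|_I$ differs in total variation from $|I|N^{-1}\sum_{\lambda_j\in I}\delta_{\lambda_j}$ by $O(\eta|I|)+o(1)$. Set
$$
\omega'=\omega E'(\lambda_I),\qquad G(u)=\min\{1,|u-\omega'|\}.
$$

Since $\beta$ is aperiodic, Rokhlin's lemma [9] gives, for each $k$, a set $Z_0\subset Z_+$ such that $Z_0,\beta Z_0,\dots,\beta^{k-1}Z_0$ are disjoint and cover all but a fraction $1/k$ of $Z_+$. Define
$$
\sigma(\Phi_t(z,0))=e^{-i\omega't}\qquad(z\in Z_0,\ 0\le t<2k),
$$
and put $\sigma=1$ elsewhere. Then $|\sigma|=1$. As $k\to\infty$, we have $\langle\sigma\circ\Phi_t,\sigma\rangle\to e^{-i\omega't}$ for each $t$, so $\mathfrak m_\sigma\to\delta_{\omega'}$ weakly. Approximating $\sigma$ in $L^4(m)$, we find an observable $A$ with
$$
\big\||\sigma_A|^2-1\big\|_{L^2(m)}\le\eta,\qquad\int G\,d\mathfrak m_{\sigma_A}\le\eta .
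$$

Let $\pi_{jk}=|A_{jk}|^2/N$ for $\lambda_j,\lambda_k\in I$. Apply (3.7) to $B=\Pi A^*\Pi A-1$ and to $B=\Pi A\Pi A^*-1$, and look at the diagonal entries. Both marginals of $\pi$ are then within $\eta+o(1)$ of the uniform distribution, in the sum of absolute differences.

By the mean value theorem,
$$
\min\{1,|L(\lambda_j-\lambda_k)-\omega|\}\le C\,G\big(L(E_j-E_k)\big)+C\eta .
$$
So (4.5) gives
$$
\sum_{j,k}\pi_{jk}\big\|f_L(\cdot-\lambda_j)-f_L(\cdot-\lambda_k-\omega/L)\big\|_{L^1}\le C\eta+o(1).
$$
Thus $I$ contributes at most $C\eta|I|+o(1)$ to (5.1), with $C$ independent of $I$ and $\eta$. Summing over the intervals and letting $\eta\to0$ completes the proof. ∎

**Remark 5.1.** The hypothesis of (ii) holds for every ergodic billiard, and also for two balls. It cannot be dropped. For $\Omega=\Sigma=(-1,1)^d$ we have $\beta^2=\mathrm{id}$, and the eigenvalues are products of one-dimensional eigenvalues. By [12], only $O(L^2)$ of the latter lie in $(1/c,1-1/c)$. Hence all but $o(c^{d-1})$ of the $\lambda_j\in I$ lie within $d/c$ of one of $O(L)$ points. Therefore $\Delta(\ell)>0$ for small $\ell$.

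### 5.2. Connection with commuting differential operators

**Theorem 5.2.** *Let $\mathscr D_c=\sum_{|\alpha|\le k}a_\alpha(x;c)(D/c)^\alpha$, where the coefficients are continuous on $\overline\Omega$ and converge uniformly to $a_\alpha(x)$ as $c\to\infty$. Suppose that the $\psi_j$ with $\lambda_j\in I$ are eigenfunctions of $\mathscr D_c$. Then*
$$
a(x,\xi)=\sum_{|\alpha|\le k}a_\alpha(x)\xi^\alpha
$$
*is invariant under $\iota_\Omega$ and $\iota_\Sigma$, $\mu$-almost everywhere. If the billiard is ergodic, $a$ is $\mu$-almost everywhere constant.*

*Proof.* Extend the coefficients to bounded continuous functions on $\mathbb R^d$, keeping the uniform convergence. Take $\chi\in C_c^\infty$ equal to $1$ on $\overline\Sigma$. Then $A=\mathscr D_c\,\chi(hD)$ is an observable with symbol $a$.

On $\Omega$ we have $\psi_j=\lambda_j^{-1}Q\psi_j$. So $\mathscr D_c$ acts on $\operatorname{ran}\Pi$ as $\Pi AQT^{-1}\Pi$. By (3.7), this operator represents $\mathcal Ja$. It commutes with $H$ by assumption, so (4.4) gives $a\circ\Phi_t=a$ for all $t$. ∎

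**Remark 5.2.** Let $\Omega=\Sigma$ be the unit ball. The ball PSWFs of order $0$ in [28] solve (1.1) and are eigenfunctions of
$$
-\nabla\cdot(\mathbf I-xx^{\mathsf t})\nabla+c^2|x|^2 .
$$
After division by $c^2$, the limiting symbol is $|\xi|^2-(x\cdot\xi)^2+|x|^2$, which equals $2-(x\cdot\xi)^2$ on $Z$. In the plunge region, this Sturm–Liouville operator therefore quantizes the conservation of the angle of incidence in a round billiard. On a stadium no such conserved quantity exists, and Theorem 4.2 describes the Slepian functions instead.
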